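\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,cite}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=black,citecolor=black}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\psd}{\mathbb{S}}
\newcommand{\her}{\mathbb{H}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\x}{\boldsymbol{x}}
\newcommand{\y}{\boldsymbol{y}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\intercal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
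\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]
\newtheorem{rem}{Remark}[section]

\title{\Large\textbf{The Optimal Size of Semidefinite Relaxations\\ for Sparse Polynomial Matrix Optimization}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Correlative sparsity shrinks Moment-SOS relaxations by passing to the cliques of a chordal extension of the sparsity graph. We ask whether any other semidefinite relaxation can do better, and answer the question for every graph. For polynomials of degree $d$ on a cube whose sparsity graph has treewidth $w$, every semidefinite relaxation with a sufficiently small constant error has size $\Omega((d/\log d)^{w+1})$, while the correlatively sparse relaxation has size $O(d^{w+1})$. For $p\times p$ polynomial matrices, the correlatively sparse hierarchy is known not to converge. We give a convergent sparse hierarchy of size $2^{O(p)}d^{w+1}$ and prove that the exponential factor is unavoidable. For $p\ge d$, size $\Omega((d/\log d)^n)$ is necessary in $n$ variables even if each monomial involves only one of them. The lower bounds are unconditional. They also show that the linear and semidefinite extension complexities of the marginal polytope of any fixed graph with $N$ labels are both $N^{w+1-o(1)}$.
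\end{abstract}

\section{Introduction}\label{sec:intro}

The subject of this paper is how much sparsity can reduce the cost of verifying polynomial matrix inequalities (PMIs) by semidefinite programming (SDP). The standard tool is the hierarchy of moment and sum of squares (SOS) relaxations \cite{Las01,SH}. For data of degree $d$ in $n$ variables, its matrices have order at least proportional to $d^n$.

Correlative sparsity is the classical remedy \cite{Waki,Las06,GNS,KM}. One joins two variables when they occur in a common monomial, completes this graph to a chordal graph, and uses one moment matrix for each maximal clique. With the best chordal extension, $n$ is replaced by $w+1$, where $w$ is the treewidth of the graph. The same exponent occurs in linear programming (LP) formulations of polynomial and discrete problems \cite{BM,KK,WJ}. The extension may add many interactions that the problem does not have. An SDP can also be far smaller than the enumeration it replaces. It is therefore not clear that $w+1$ is the right exponent.

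Less is understood for polynomial matrix optimization (PMO), that is, for
\begin{equation}\label{eq:pmo}
\lambda^\star(F)\coloneqq\min_{\x\in\K}\ \lambda_{\min}(F(\x)),
\end{equation}
where $F$ is a symmetric $p\times p$ polynomial matrix and $\K$ is a compact set, typically defined by PMIs. Miller, Wang and Guo \cite{MWG} developed sparse relaxations of \eqref{eq:pmo}. They found that the correlatively sparse hierarchy can fail to converge for $p=2$, even under the running intersection property. Guo \cite{Guo} recovered convergence when the summands of $F$ commute pointwise. These results leave open whether some other sparse certificate works for all $F$, and at what cost.

Earlier lower bounds do not determine the exponent. Under the exponential time hypothesis, Marx \cite{Marx} ruled out running time $N^{o(w/\log w)}$ for constraint satisfaction with $N$ labels. Faenza, Mu\~noz and Pokutta \cite{FMP} proved conditional hardness of sparse polynomial optimization, and showed that \emph{some} $0/1$ sets of treewidth $w$ need SDPs of size exponential in $w$. Aboulker et al.\ \cite{AFHMS} proved LP lower bounds exponential in $w$ for correlation polytopes of graphs in proper minor-closed classes. Lee, Raghavendra and Steurer \cite{LRS} derived SDP size bounds from SOS degree bounds, with a loss of about a factor two in the exponent. Very recently, exponential SDP lower bounds were obtained for perfect matching \cite{OpenAI} and for constraint satisfaction \cite{KL}, as the number of variables grows.

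We obtain the following results, which are collected in Table \ref{tab}.
\begin{enumerate}
\item For \emph{every} graph of treewidth $w$, every semidefinite relaxation with a small enough constant error has size $\Omega((d/\log d)^{w+1})$ (Theorem \ref{thm:main}). On the cube, the correlatively sparse relaxation matches this up to the logarithmic factor (Theorem \ref{thm:upper}).
\item For matrix objectives on the cube, a convergent sparse hierarchy has size $2^{O(p)}d^{w+1}$ (Theorem \ref{thm:net}). The factor $2^{O(p)}$ cannot be replaced by $2^{o(p)}$, and for $p\ge d$ no sparsity graph lowers the exponent of $d$ below $n$ (Theorem \ref{thm:matrix}). In particular, no reformulation of the sparse matrix Positivstellensatz can be both convergent and of size polynomial in $p$ and $d^{w+1}$.
\item The junction tree LP has optimal size, up to a polylogarithmic factor, among all semidefinite lifts of the marginal polytope of any fixed graph (Corollary \ref{cor:marginal}).
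\end{enumerate}

\begin{table}[ht]
\centering
\caption{Size of the smallest relaxation on the cube. The graph and a sufficiently small error are fixed, constant factors are omitted, and $\kappa>0$ is an absolute constant.}\label{tab}
\begin{tabular}{lll}
\toprule
matrix size & lower bound & upper bound\\
\midrule
$p$ fixed & $(d/\log d)^{w+1}$ & $d^{w+1}$\\
$p=o(\log d)$ & $(d/\log d)^{w+1}$ & $d^{w+1+o(1)}$\\
$p\ge 20n\log d$ & $d^{\kappa n}$ & $p\,d^{n}$\\
$p\ge d$ & $(d/\log d)^{n}$ & $p\,d^{n}$\\
\bottomrule
\end{tabular}
\end{table}

The proof has two parts. The first converts SOS degree into SDP size with no loss in the exponent. Its plan, including the use of pattern matrices, comes from \cite{LRS}. We give a full proof because we need both the exact exponent and a version for weighted decompositions. We have not compared this proof with those in \cite{OpenAI,KL}, and the novelty we claim lies in the results listed above. The second part shows that pairwise interactions on any graph can force SOS degree $w+1$. This is more than locality suggests, since the square of a sum of functions of $w$ variables involves up to $2w$ variables at a time. We split an integer vector into additive shares and place the shares on a bramble. Brambles were used earlier for lower bounds on consistency algorithms and Sherali--Adams relaxations \cite{ABD,CRZ}.

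Section \ref{sec:prelim} fixes the model and states the known results that we use. Sections \ref{sec:lift} and \ref{sec:degree} contain the two parts just described. Sections \ref{sec:scalar} and \ref{sec:matrix} treat scalar and matrix objectives, and Section \ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$. The real symmetric matrices of order $p$ form $\psd^p$, and the positive semidefinite (PSD) ones form $\psd^p_+$. The cone of complex Hermitian PSD matrices is $\her^p_+$. The symbols $|\cdot|$ and $\|\cdot\|$ denote the Euclidean and spectral norms, and $\|F\|_\K=\max_{\x\in\K}\|F(\x)\|$. Degrees are total degrees and logarithms are natural. Expectations over finite sets refer to the uniform distribution.

\subsection{Graph Theory}
Let $\G$ be a graph on $[n]$. A \emph{tree decomposition} is a family of bags $\mI_1,\dots,\mI_b\subseteq[n]$, placed on the nodes of a tree, such that every edge lies in a bag and the bags containing any given vertex form a nonempty subtree. Every clique then lies in a bag. The \emph{treewidth} $\tw(\G)$ is the least $w$ such that some tree decomposition has bags of size at most $w+1$. One can take the bags to be the maximal cliques of a chordal extension, and then $b\le n$.

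A \emph{bramble} is a family of nonempty connected vertex sets, any two of which intersect or are joined by an edge.

\begin{thm}[Seymour and Thomas \cite{ST}]\label{thm:bramble}
A graph of treewidth $w$ has a bramble $\cB_1,\dots,\cB_t$ such that every set of at most $w$ vertices is disjoint from some $\cB_i$.
\end{thm}

Let $\cP(\G,d,p)$ be the space of symmetric $p\times p$ polynomial matrices of degree at most $d$ in which the variables of each monomial form a clique of $\G$. A function on a product set $\Omega^n$ is \emph{$\G$-pairwise} if it is a sum of terms, each depending on one coordinate or on two adjacent coordinates. The next lemma is the usual dynamic programming argument.

\begin{lem}\label{lem:dp}
Let $\Omega$ be a finite set or a compact interval. Let $H=\sum_{\ell}H_\ell$ be nonnegative on $\Omega^n$, where $H_\ell$ is a continuous real function of the variables in $\mI_\ell$. Then $H=\sum_\ell h_\ell$, where $h_\ell$ is a continuous nonnegative function of the variables in $\mI_\ell$.
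\end{lem}
\begin{proof}
Let $\mI_b$ be a leaf with neighbor $\mI_a$, and let $g$ be the minimum of $H_b$ over the variables in $\mI_b\setminus\mI_a$. Put $h_b=H_b-g$, replace $H_a$ by $H_a+g$, and delete the leaf. The remaining sum is a partial minimum of $H$, so it is nonnegative. Conclude by induction on $b$.
\end{proof}

\subsection{Semidefinite Relaxations}
We use the model of \cite{LRS}, adapted to \eqref{eq:pmo}.

\begin{defn}\label{def:relax}
A \emph{semidefinite relaxation of size $\sigma\ge1$} for a class $\cP$ of polynomial matrices on $\K$ consists of an affine subspace $\mathcal A\subseteq\psd^\sigma$, matrices $Z_{\x,\y}\in\mathcal A\cap\psd_+^\sigma$ for $\x\in\K$ and unit vectors $\y\in\R^p$, and matrices $C_F\in\psd^\sigma$ for $F\in\cP$, such that
\[
\tr(C_FZ_{\x,\y})=\y^\T F(\x)\y .
\]
Its \emph{value} at $F$ is $\lambda(F)=\inf\{\tr(C_FZ)\mid Z\in\mathcal A\cap\psd^\sigma_+\}$, which is at most $\lambda^\star(F)$. It has \emph{error at most $\eps$} if $\lambda(F)\ge\lambda^\star(F)-\eps\|F\|_\K$ for all $F\in\cP$. The least size of such a relaxation for $\cP(\G,d,p)$ is denoted by $\sigma_\K(\G,d,p,\eps)$.
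\end{defn}

The size is the sum of the orders of all PSD blocks, and a linear inequality counts as a block of order one. The feasible region does not depend on $F$. There is no restriction on the number of equations or on the map $F\mapsto C_F$. Moment relaxations are of this form: $Z$ collects the moment and localizing matrices, and $Z_{\x,\y}$ comes from the measure $\y\y^\T\delta_{\x}$. SOS relaxations are never stronger than their moment duals, so our lower bounds cover them too.

The \emph{PSD rank} of a nonnegative matrix $M$ is the least $\sigma$ such that $M(s,X)=\tr(A(s)B(X))$ with $A(s),B(X)\in\psd_+^\sigma$. The following is the factorization theorem of \cite{GPT,FMPTW}.

\begin{lem}\label{lem:factor}
Fix $\lambda_0\in\R$ and a relaxation of size $\sigma$. Consider the matrix with entries $\y^\T(F(\x)-\lambda_0I_p)\y$, whose rows are the pairs $(\x,\y)\in\K\times\R^p$ and whose columns are the $F$ with $\lambda(F)\ge\lambda_0$. Its PSD rank is at most $\sigma+1$.
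\end{lem}
\begin{proof}
By scaling rows we may assume $|\y|=1$. Restrict to the range of a feasible matrix of maximal rank. This range contains the range of every feasible matrix, and Slater's condition now holds. Strong duality gives $B_F\succeq0$ and $\beta_F\ge0$ with $\tr(C_FZ)-\lambda_0=\tr(B_FZ)+\beta_F$ for all feasible $Z$. Use the factors $Z_{\x,\y}\oplus1$ and $B_F\oplus\beta_F$.
\end{proof}

\begin{defn}
A \emph{PSD decomposition} of a finite matrix $M$ is a finite sum
\[
M(s,X)=\sum_\theta\tr\bigl(A_\theta(s)B_\theta(X)\bigr)
\]
with Hermitian PSD matrices of arbitrary orders. Its \emph{weight} is $\sum_\theta\bigl(\max_s\tr A_\theta(s)\bigr)\bigl(\max_X\tr B_\theta(X)\bigr)$.
\end{defn}

The next lemma is a form of the rescaling in \cite{BDP}.

\begin{lem}\label{lem:rescale}
A nonzero finite matrix $M$ of PSD rank $\sigma$ has a PSD decomposition of weight at most $\sigma\max M$.
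\end{lem}
\begin{proof}
By minimality of $\sigma$, the matrices $A(s)$ have no common kernel. Let $\bar A\succ0$ maximize the determinant on their convex hull. Optimality gives $\tr(\bar A^{-1}A(s))\le\sigma$, and convexity gives $\tr(\bar AB(X))\le\max M$. Use the factors $\bar A^{-1/2}A(s)\bar A^{-1/2}$ and $\bar A^{1/2}B(X)\bar A^{1/2}$.
\end{proof}

\subsection{Sums of Squares on Finite Sets}
Let $\Omega$ be finite. Consider the linear span of the real functions on $\Omega^n$ that depend on at most $k$ coordinates, and let $\Sigma_k$ be the cone of sums of squares of its elements. This cone is closed, because in an orthonormal basis the trace of a Gram matrix equals the mean of the function it represents. The \emph{SOS degree} of $f\ge0$ is the least $k$ with $f\in\Sigma_k$. Throughout, $\psi(a)\coloneqq a(a-1)$, which is nonnegative on $\Z$.

\begin{thm}[Grigoriev \cite{Gri}; see also \cite{LRS}]\label{thm:knapsack}
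For $j\ge1$, the function $\psi(u_1+\dots+u_{2j+1}-j)$ on $\{0,1\}^{2j+1}$ does not belong to $\Sigma_j$.
\end{thm}

\subsection{Matrix Entropy}
Fix $\gamma\in(1,2]$. For a random Hermitian PSD matrix $B$ taking finitely many values, put
\[
\Ent(B)\coloneqq\E\tr B^\gamma-\tr(\E B)^\gamma\ge0 .
\]

\begin{thm}[Chen and Tropp \cite{CT}]\label{thm:CT}
If $B$ is a function of independent random variables $\xi$ and $\zeta$, then $\Ent(B)\le\E\Ent(B\mid\xi)+\E\Ent(B\mid\zeta)$.
\end{thm}

Here $\Ent(B\mid\xi)$ is computed in the conditional distribution, so $\E\Ent(B\mid\xi)=\Ent(B)-\Ent(\E[B\mid\xi])$. The theorem therefore says that $\Ent(\E[B\mid\xi])+\Ent(\E[B\mid\zeta])\le\Ent(B)$. By induction, if $B$ is a function of independent variables $\xi_1,\dots,\xi_N$, then
\begin{equation}\label{eq:super}
\sum_{a=1}^N\Ent(\E[B\mid\xi_a])\le\Ent(B).
\end{equation}

\section{From SOS Degree to PSD Rank}\label{sec:lift}

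Let $\Omega$ be a set with $q$ elements. A \emph{table} is an array $X=(X_i(a))_{i\in[n],a\in[N]}$ with entries in $\Omega$. For $s\in[N]^n$, put $X[s]=(X_1(s_1),\dots,X_n(s_n))$. The \emph{pattern matrix} of $f\colon\Omega^n\to\R$ has rows $s$, columns $X$ and entries $f(X[s])$. This section bounds its PSD rank from below.

\subsection{Gram Matrices of Conditional Expectations}
Let $\chi_0=1,\chi_1,\dots,\chi_{q-1}$ be a real orthonormal basis of $L^2(\Omega)$. For $N\ge9$, set
\[
\gamma=1+\frac1{\log N},\qquad \Lambda=\frac{N}{e(1+\log N)} .
\]
Then $1<\gamma\le2$, $1\le\Lambda\le N$ and $\Lambda^\gamma\le e\Lambda$. Hence
\begin{equation}\label{eq:param}
\gamma\Lambda^\gamma\le(\gamma-1)N .
\end{equation}
Define the weighted basis vector $\bm(u)=\bigl(1,\Lambda^{-1/2}\chi_1(u),\dots,\Lambda^{-1/2}\chi_{q-1}(u)\bigr)^\T$ for $u\in\Omega$. For $u\in\Omega^n$, put $\bm(u)=\bm(u_1)\otimes\dots\otimes\bm(u_n)$.

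\begin{lem}\label{lem:klein}
For Hermitian PSD matrices $Y$ and $Z$,
\[
(\gamma-1)\tr\bigl(Z^{\gamma-1}(Y^{1/2}-Z^{1/2})^2\bigr)\le\tr Y^\gamma-\tr Z^\gamma-\gamma\tr\bigl(Z^{\gamma-1}(Y-Z)\bigr).
\]
\end{lem}
\begin{proof}
By cyclicity, both sides are linear combinations of terms $\tr(\varphi_1(Y)\varphi_2(Z))$. Expand these in eigenbases of $Y$ and $Z$. Each side becomes the sum of its scalar version over all pairs of eigenvalues $y,z$, with the same nonnegative weights. So it suffices to treat scalars. The case $z=0$ is clear. For $z>0$ and $a=\sqrt{y/z}$, the right side minus the left side is
\[
z^\gamma a\bigl(a^{2\gamma-1}-1-(2\gamma-1)(a-1)\bigr),
\]
which is nonnegative by convexity of $a^{2\gamma-1}$.
\end{proof}

\begin{prop}\label{prop:gram}
Let $B$ map tables to $\her_+^\sigma$. There are matrices $Q_s\in\her_+^{q^n\sigma}$, $s\in[N]^n$, such that
\[
\E\bigl[B(X)\bigm|X[s]=u\bigr]=(\bm(u)\otimes I_\sigma)^\T Q_s(\bm(u)\otimes I_\sigma)\quad\text{for all }u\in\Omega^n,
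\qquad
\E_s\tr Q_s^\gamma\le\E_X\tr B(X)^\gamma .
\]
\end{prop}
\begin{proof}
First let $n=1$. Put $\bar B=\E B$ and $B_s(u)=\E[B\mid X(s)=u]$. Expand the PSD square root as $B_s(u)^{1/2}=\sum_j\chi_j(u)R_j$, where the Hermitian coefficients $R_j$ depend on $s$. Let
\[
W=\bigl[R_0,\ \Lambda^{1/2}R_1,\ \dots,\ \Lambda^{1/2}R_{q-1}\bigr],\qquad Q_s=W^*W,\qquad V_s=\sum_{j\ge1}R_j^2 .
\]
Since $W(\bm(u)\otimes I_\sigma)=B_s(u)^{1/2}$, the required identity holds.

Orthonormality gives $\bar B=R_0^2+V_s$. Thus $WW^*=\bar B+(\Lambda-1)V_s\preceq\Lambda\bar B$, and this matrix has the same nonzero eigenvalues as $Q_s$. The function $a\mapsto\tr(\bar B+aV_s)^\gamma$ is convex, and $a\mapsto a^{\gamma-1}$ is operator monotone. Therefore
\begin{equation}\label{eq:Q}
\tr Q_s^\gamma\le\tr\bar B^\gamma+\gamma(\Lambda-1)\tr\bigl(V_s(WW^*)^{\gamma-1}\bigr)\le\tr\bar B^\gamma+\gamma\Lambda^\gamma\tr(V_s\bar B^{\gamma-1}).
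\end{equation}
Next, $\E_u(B_s(u)^{1/2}-\bar B^{1/2})^2=(R_0-\bar B^{1/2})^2+V_s\succeq V_s$. Apply Lemma \ref{lem:klein} with $Y=B_s(u)$ and $Z=\bar B$, and average over $u$. The linear term vanishes, and we get
\[
(\gamma-1)\tr(V_s\bar B^{\gamma-1})\le\Ent(B_s).
\]
Insert this in \eqref{eq:Q} and average over $s$. By \eqref{eq:super} and \eqref{eq:param},
\[
\E_s\tr Q_s^\gamma\le\tr\bar B^\gamma+\frac{\gamma\Lambda^\gamma}{(\gamma-1)N}\Ent(B)\le\tr\bar B^\gamma+\Ent(B)=\E\tr B^\gamma .
\]

For $n>1$, write $X=(X',X_n)$, $s=(s',s_n)$ and $u=(u',u_n)$. For each fixed $X'$, apply the case $n=1$ to $X_n\mapsto B(X',X_n)$. This gives matrices $Q_{s_n}(X')\in\her_+^{q\sigma}$. For each $s_n$, apply the induction hypothesis to $X'\mapsto Q_{s_n}(X')$ to obtain $Q_s$. The identities compose because $(\bm(u')\otimes I_{q\sigma})(\bm(u_n)\otimes I_\sigma)=\bm(u)\otimes I_\sigma$. Finally,
\[
\E_s\tr Q_s^\gamma\le\E_{s_n}\E_{X'}\tr Q_{s_n}(X')^\gamma\le\E_X\tr B(X)^\gamma .\qedhere
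\]
\end{proof}

\subsection{The Lifting Theorem}

\begin{thm}\label{thm:lift}
Let $k\ge1$, and let $f\colon\Omega^n\to\R$ be nonnegative with $f\notin\Sigma_{k-1}$. There are $\delta,c>0$ such that the following holds for all $N\ge9$. If $M$ is a nonnegative matrix with $|M(s,X)-f(X[s])|\le\delta$ for all $s$ and $X$, then the weight of every PSD decomposition of $M$, and the PSD rank of $M$, are at least $c\,(N/\log N)^k$.
\end{thm}
\begin{proof}
Let $2\delta>0$ be the $L^1$ distance from $f$ to the closed cone $\Sigma_{k-1}$. Put
\[
\bar M(u)=\E_s\E\bigl[M(s,X)\bigm|X[s]=u\bigr].
\]
Then $|\bar M-f|\le\delta$, so $\bar M$ has $L^1$ distance at least $\delta$ from $\Sigma_{k-1}$.

Consider a PSD decomposition of $M$ of weight $\nu$, and one of its terms $\tr(A(s)B(X))$, with $\tr A\le\alpha$ and $\tr B\le\beta$. Take $Q_s$ from Proposition \ref{prop:gram} and view it as a $q^n\times q^n$ block matrix. The matrix with entries $\tr(A(s)(Q_s)_{jj'})$ is PSD. Its diagonal entries are at most $\alpha\|Q_s\|$, and
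\[
\E_s\|Q_s\|\le(\E_s\tr Q_s^\gamma)^{1/\gamma}\le(\E\tr B^\gamma)^{1/\gamma}\le\beta .
\]
Average these matrices over $s$, sum over all terms, and take the real part. This gives a real matrix $\Gamma\succeq0$ with
\[
\bar M(u)=\bm(u)^\T\Gamma\,\bm(u),\qquad \Gamma_{jj}\le\nu\quad\text{for all }j .
\]

The entry of $\bm(u)$ indexed by $j\in\{0,\dots,q-1\}^n$ is $\Lambda^{-|j|_0/2}\prod_i\chi_{j_i}(u_i)$, where $|j|_0$ counts the nonzero $j_i$. Split $g(u)=\Gamma^{1/2}\bm(u)$ as $g_0+g_1$, where $g_0$ collects the indices with $|j|_0<k$. Then $|g_0|^2\in\Sigma_{k-1}$, and orthonormality gives
\[
\E|g_1|^2\le q^n\nu\Lambda^{-k},\qquad \E|g_0|^2\le\E|g|^2=\E\bar M\le\max f+\delta .
\]
Since $\bar M-|g_0|^2=\langle g_1,g+g_0\rangle$, the Cauchy--Schwarz inequality yields
\[
\delta^2\le4(\max f+\delta)\,q^n\nu\Lambda^{-k}.
\]
As $\Lambda\ge N/(2e\log N)$, this bounds the weight. The bound on the PSD rank follows from Lemma \ref{lem:rescale}, after decreasing $c$.
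\end{proof}

\section{SOS Degree and Treewidth}\label{sec:degree}

We now find the largest SOS degree of a nonnegative pairwise function. The first subsection handles complete graphs, and the second passes to arbitrary graphs.

\subsection{Quadratic Functions of a Sum}

\begin{prop}\label{prop:shares}
For every $t\ge1$ there are an integer $m$, a quadratic polynomial $P$ that is nonnegative on $\Z^m$, and a finite set $\Omega_0\subseteq\Z^m$ such that the function $P(z_1+\dots+z_t)$ on $\Omega_0^t$ does not belong to $\Sigma_{t-1}$.
\end{prop}

The idea is to store a hard pattern matrix among the values of $P$. A representation in $\Sigma_{t-1}$ would then give that matrix a PSD decomposition of too small a weight.

\begin{proof}
\emph{Step 1: the polynomial $P$.} Let $k=8t+1$ and $h(u)=\psi(u_1+\dots+u_k-4t)$ on $\{0,1\}^k$. By Theorem \ref{thm:knapsack}, $h\notin\Sigma_{4t}$. Let $\delta$ and $c$ be the constants that Theorem \ref{thm:lift} gives for $h$ and the exponent $4t+1$. The integer $N\ge9$ is fixed at the end of the proof. Below, $C_1,C_2,C_3$ depend only on $t$.

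Regard a table $X$ as a vector in $\{0,1\}^{kN}$, and let $\mathbf 1_s\in\{0,1\}^{kN}$ indicate the positions $(i,s_i)$. Then $h(X[s])=\psi(\langle\mathbf 1_s,X\rangle-4t)$. Let $m=2(kN)^2$, and write $\ell\in\Z^m$ as a pair $(\alpha,\beta)$ of square matrices of order $kN$. Define
\begin{align*}
P_0(\ell)&=\sum_{i,j}\alpha_{ij}\beta_{ij}-k\sum_i\alpha_{ii}\beta_{ii}+4t(4t+1),\\
\Pi(\ell)&=\sum_{i,j}\bigl(\psi(\alpha_{ij})+\psi(\alpha_{ii}+\alpha_{jj}-2\alpha_{ij})+\psi(\beta_{ij})+\psi(\beta_{ii}+\beta_{jj}-2\beta_{ij})\bigr),
\end{align*}
and $P=P_0+(k+1)m\Pi$.

On $\Z^m$ the function $\Pi$ takes nonnegative integer values. It vanishes exactly at the pairs $(aa^\T,bb^\T)$ with $0/1$ vectors $a,b$, and there $P=\psi(\langle a,b\rangle-4t)\ge0$. Suppose instead that $\Pi(\ell)\ge1$. The inequality $x^2\le2\psi(x)+1$ gives $|\ell|^2\le2\Pi+m$, so
\[
P_0\ge-\tfrac12(k+1)|\ell|^2\ge-(k+1)m\Pi .
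\]
Thus $P\ge0$ on $\Z^m$. With $\ell(s,X)=(\mathbf 1_s\mathbf 1_s^\T,XX^\T)\in\{0,1\}^m$, we also have
\begin{equation}\label{eq:P}
P(\ell(s,X))=h(X[s]),\qquad P\le C_1m^2\ \text{ on }\{0,1\}^m .
\end{equation}

\emph{Step 2: a difference equation.} Suppose that the proposition fails for this $P$. For an integer $R\ge1$, take $\Omega_0=\{z\in\Z^m\mid\|z\|_\infty\le t(R+1)\}$. Then $P(z_1+\dots+z_t)=|g(z)|^2$ on $\Omega_0^t$, where $g=g^{(1)}+\dots+g^{(t)}$ is vector-valued and $g^{(i)}$ does not depend on $z_i$. Extend each $g^{(i)}$ by zero, as a function of its $t-1$ arguments. Then $g$ is defined on all of $(\Z^m)^t$.

Use the coordinates $\ell=z_1+\dots+z_t$ and $v=(z_2,\dots,z_t)\in\Z^{m(t-1)}$. Let $V_R$ be the set of $v$ with $\|v\|_\infty\le R$. By the choice of $\Omega_0$,
\begin{equation}\label{eq:norm}
|g(\ell,v)|^2=P(\ell)\qquad\text{for }\ell\in\{0,1\}^m,\ v\in V_{R+1}.
\end{equation}
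For $j\in[m]$ and $i\in[t]$, define commuting shift operators by
\[
(T_jg)(\ell,v)=g(\ell+e_j,v),\qquad (U_{i,j}g)(\ell,v)=g(\ell,v-e_{i,j}).
\]
Here $e_{1,j}=0$, and for $i\ge2$ the vector $e_{i,j}$ is the $j$-th unit vector in the block $z_i$ of $v$. The operator $T_jU_{i,j}^{-1}$ adds $e_j$ to $z_i$ and fixes the other blocks of $z$. Hence $T_j-U_{i,j}$ annihilates $g^{(i)}$, and
\begin{equation}\label{eq:kill}
\prod_{i=1}^t(T_{j_i}-U_{i,j_i})\,g=0\qquad\text{for all }j_1,\dots,j_t\in[m].
\end{equation}

\emph{Step 3: a short expansion.} Fix $\ell\in\{0,1\}^m$. Write $T^{(a,b)}=\prod_{a<j<b}T_j^{\ell_j}$ and $U_i^{(a,b)}=\prod_{a<j<b}U_{i,j}^{\ell_j}$. Replacing the factors $T_j$ by $U_{i,j}$ one at a time gives the telescoping identity
\[
T^{(a,m+1)}=U_i^{(a,m+1)}+\sum_{j>a}\ell_j\,U_i^{(a,j)}\,(T_j-U_{i,j})\,T^{(j,m+1)} .
\]
Apply it to $T^{(0,m+1)}$ with $i=1$, then to each remaining factor $T^{(j,m+1)}$ with $i=2$, and so on up to $i=t$. The terms with $t$ differences annihilate $g$ by \eqref{eq:kill}. This leaves
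\[
T^{(0,m+1)}g=\sum_J\ell^J\,U_1^{(0,j_1)}U_2^{(j_1,j_2)}\cdots U_{r+1}^{(j_r,m+1)}\prod_{i=1}^r(T_{j_i}-U_{i,j_i})\,g ,
\]
where $J=\{j_1<\dots<j_r\}$ runs over the subsets of $[m]$ with $0\le r<t$, and $\ell^J=\prod_{j\in J}\ell_j$. There are at most $(m+1)^{t-1}$ such subsets. Evaluating at $(0,v)$, we obtain
\begin{equation}\label{eq:expand}
g(\ell,v)=\sum_J\ell^J\,g_J\bigl(v+\omega_J(\ell)\bigr),\qquad
g_J(v)\coloneqq\Bigl(\prod_{i=1}^r(T_{j_i}-U_{i,j_i})\,g\Bigr)(0,v).
\end{equation}
The shift $\omega_J(\ell)$ is a linear function of $\ell$ and satisfies $\|\omega_J(\ell)\|_\infty\le1$. The functions $g_J$ do not depend on $\ell$. For $v\in V_R$, the vector $g_J(v)$ is a signed sum of fewer than $2^t$ values of $g$ on $\{0,1\}^m\times V_{R+1}$. By \eqref{eq:P} and \eqref{eq:norm},
\begin{equation}\label{eq:gJ}
|g_J(v)|^2\le C_2m^2\qquad\text{for }v\in V_R .
\end{equation}

\emph{Step 4: a decomposition of small weight.} Let $\tilde g_J$ equal $g_J$ on $V_R$ and zero elsewhere. Define $\tilde g$ by \eqref{eq:expand} with $\tilde g_J$ in place of $g_J$, and put
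\[
M_R(s,X)=\frac1{|V_R|}\sum_v\bigl|\tilde g(\ell(s,X),v)\bigr|^2 .
\]
For $v\in V_{R-1}$ the summand equals $h(X[s])$, and for $v\notin V_{R+1}$ it is zero. For the other $v$ it is bounded independently of $R$, by \eqref{eq:gJ}. Hence $M_R(s,X)\to h(X[s])$ as $R\to\infty$. Choose $R$ so large that all entries are within $\delta$ of their limits.

Identify $V_{R+1}$ with the group $(\Z/(2R+3)\Z)^{m(t-1)}$. A shift by $\omega_J(\ell)$ keeps the support of $\tilde g_J$ inside $V_{R+1}$, so it agrees with the shift in this group. Let $\hat g_{J,\iota}(\theta)$ be the unitary Fourier transform of the $\iota$-th component of $\tilde g_J$ at the character $\theta$. Parseval's identity gives
\[
M_R(s,X)=\frac1{|V_R|}\sum_{\theta,\iota}\Bigl|\sum_J\ell^J\,\theta(\omega_J(\ell))\,\hat g_{J,\iota}(\theta)\Bigr|^2,\qquad\ell=\ell(s,X).
\]
Half of the coordinates of $\ell(s,X)$ depend only on $s$, and the other half only on $X$. Since $\omega_J$ is linear, we can write $\ell^J\theta(\omega_J(\ell))=a_J(s)b_J(X)$ with $|a_J|,|b_J|\le1$. The squared modulus indexed by $(\theta,\iota)$ is therefore $\tr(A(s)B(X))$, where $A(s)$ and $B(X)$ are the rank-one PSD matrices generated by the vectors $(\overline{a_J(s)})_J$ and $(b_J(X)\hat g_{J,\iota}(\theta))_J$. They satisfy
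\[
\tr A(s)\le(m+1)^{t-1},\qquad\tr B(X)\le\sum_J|\hat g_{J,\iota}(\theta)|^2 .
\]
By Parseval's identity and \eqref{eq:gJ}, this PSD decomposition of $M_R$ has weight at most
\[
\frac{(m+1)^{t-1}}{|V_R|}\sum_J\sum_{v\in V_R}|g_J(v)|^2\le C_2(m+1)^{2t-2}m^2\le C_3N^{4t}.
\]
Theorem \ref{thm:lift} says that the weight is at least $c\,(N/\log N)^{4t+1}$. If $N$ is chosen large enough in terms of $t$, this is a contradiction.
\end{proof}

\subsection{Arbitrary Graphs}

\begin{thm}\label{thm:degree}
Let $\G$ be a graph on $[n]$ with treewidth $w$. Over any finite set $\Omega$, every nonnegative $\G$-pairwise function has SOS degree at most $w+1$. For some finite $\Omega$, there is a nonnegative $\G$-pairwise function of SOS degree exactly $w+1$.
\end{thm}
\begin{proof}
The first claim follows from Lemma \ref{lem:dp}, since each $h_\ell$ is the square of a function of at most $w+1$ coordinates.

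For the second, take the bramble $\cB_1,\dots,\cB_t$ of Theorem \ref{thm:bramble}, and take $P$ and $\Omega_0$ from Proposition \ref{prop:shares} for this $t$. Because $P$ is quadratic, $P(z_1+\dots+z_t)=\sum_{i\le j}P_{ij}(z_i,z_j)$ for suitable functions $P_{ij}$. Let $\Omega=\Omega_0^t$, so that each vertex $v$ carries a tuple $(u_{v,1},\dots,u_{v,t})$. For $i\le j$, choose vertices $v_{ij}\in\cB_i$ and $v'_{ij}\in\cB_j$ that are equal or adjacent. Put
\[
f(u)=\sum_{i\le j}P_{ij}\bigl(u_{v_{ij},i},\,u_{v'_{ij},j}\bigr)+\mu\sum_{i=1}^t\ \sum_{\text{edges }\{v,v'\}\subseteq\cB_i}\mathbf 1[u_{v,i}\ne u_{v',i}],
\]
where $\mu=\sum_{i\le j}\max|P_{ij}|$. This function is $\G$-pairwise. If one of the indicators equals $1$, then $f(u)\ge0$ by the choice of $\mu$. Otherwise, as $\cB_i$ is connected, $u_{v,i}$ has a common value $z_i$ for all $v\in\cB_i$. In that case $f(u)=P(z_1+\dots+z_t)\ge0$.

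Now substitute $u_{v,i}=z_i$ for $v\in\cB_i$, and a fixed element of $\Omega_0$ for every other $u_{v,i}$. Then $f$ becomes $P(z_1+\dots+z_t)$. Any set of at most $w$ vertices misses some $\cB_i$, so a function of those vertices becomes independent of $z_i$. Thus $f\in\Sigma_w$ would imply $P(z_1+\dots+z_t)\in\Sigma_{t-1}$, which is false.
\end{proof}

Theorems \ref{thm:lift} and \ref{thm:degree} combine to give the source of all our lower bounds.

\begin{cor}\label{cor:hard}
For every graph $\cH$ on $[k]$, there are a finite set $\Omega$, a nonnegative $\cH$-pairwise function $f$ on $\Omega^k$, and $\delta,c>0$ with the following property. For all $N\ge9$, every nonnegative matrix whose entries are within $\delta$ of $f(X[s])$ has PSD rank at least $c\,(N/\log N)^{\tw(\cH)+1}$.
\end{cor}

The \emph{marginal polytope} of $\G$ with $N$ labels is the convex hull, over $s\in[N]^n$, of the vectors with coordinates $\mathbf 1[s_i=a]$ for vertices $i$ and $\mathbf 1[s_i=a,\,s_j=a']$ for edges $\{i,j\}$. The junction tree construction writes it as a projection of a polytope with at most $nN^{w+1}$ facets \cite{WJ,KK}.

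\begin{cor}\label{cor:marginal}
For every graph $\G$ of treewidth $w$ there is $c>0$ such that, for all $N\ge2$, every linear or semidefinite lift of its marginal polytope with $N$ labels has size at least $c\,(N/\log N)^{w+1}$.
\end{cor}
\begin{proof}
The linear functions on the polytope correspond to the $\G$-pairwise functions on $\K=[N]^n$. A lift thus gives a relaxation with error zero for these functions. For every table $X$, the function $s\mapsto f(X[s])$ from Corollary \ref{cor:hard} is nonnegative and $\G$-pairwise. Apply Lemma \ref{lem:factor} with $\lambda_0=0$, and decrease $c$ to cover $N<9$.
\end{proof}

\section{Correlative Sparsity for Scalar Objectives}\label{sec:scalar}

\subsection{The Sparse Moment Relaxation}
Let $\K=[-1,1]^n$, and fix a tree decomposition $\mI_1,\dots,\mI_b$ of $\G$ with $b\le n$ bags of size at most $w+1$. Describe $\K$ by the inequalities $g_J\coloneqq\prod_{i\in J}(1-x_i^2)\ge0$, where $J$ is a subset of a bag. The correlatively sparse moment relaxation of order $r$ is \cite{Waki,MWG}
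\begin{equation}\label{eq:mom}
\begin{cases}
\inf\limits_L&L(F)\\
\mathrm{s.t.}&L(g_J\,\varphi\varphi^\T)\ge0,\quad\ell\in[b],\ J\subseteq\mI_\ell,\ \varphi\in\R[\x(\mI_\ell)]^p,\ \deg\varphi\le r-|J|,\\
&L(I_p)=1 .
\end{cases}
\end{equation}
Here $\x(\mI_\ell)=(x_i)_{i\in\mI_\ell}$, and $L$ is a linear functional on the span of the symmetric polynomial matrices of degree at most $2r$ in the variables of one bag. The size of \eqref{eq:mom} is at most $np\,2^{w+1}\binom{r+w+1}{w+1}$. The choice $b=1$, $\mI_1=[n]$ gives the dense relaxation, with $w+1$ replaced by $n$.

The next theorem is an instance of the polynomial kernel method \cite{FF,LS,KMR}. We include the proof to show that the required order is linear in $d$.

\begin{thm}\label{thm:upper}
Let $0<\eps\le1$ and $d\ge1$, let $m$ be an even integer with $m\ge d\sqrt{26n/\eps}$, and let $r=(w+1)m/2$. Assume that $p=1$ or $b=1$. Then every $L$ satisfying the inequalities in \eqref{eq:mom} obeys
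\begin{equation}\label{eq:Lbound}
L(F)\ge\bigl(\lambda^\star(F)-\eps\|F\|_\K\bigr)L(I_p)\qquad\text{for all }F\in\cP(\G,d,p).
\end{equation}
Consequently, with $w=\tw(\G)$ and a constant $C_n$ depending only on $n$,
\[
\sigma_\K(\G,d,1,\eps)\le C_n\bigl(d/\sqrt\eps\bigr)^{w+1},\qquad\sigma_\K(\G,d,p,\eps)\le C_n\,p\,\bigl(d/\sqrt\eps\bigr)^{n}.
\]
\end{thm}
\begin{proof}
The Fej\'er--Korovkin kernel
\[
k_m(\theta)=\frac2{m+2}\Bigl|\sum_{j=0}^m\sin\frac{(j+1)\pi}{m+2}\,e^{\mathrm ij\theta}\Bigr|^2
\]
is even, has mean $1$, and has first Fourier coefficient $\cos(\pi/(m+2))$. Since $\theta^2\le\frac{\pi^2}2(1-\cos\theta)$ on $[-\pi,\pi]$, its second moment is at most $26/m^2$. Let $S_i$ be convolution with $k_m$ in the angle $\theta_i$, where $x_i=\cos\theta_i$, and put $S=S_1\cdots S_n$. Each $S_i$ is a contraction for $\|\cdot\|_\K$ that acts diagonally on Chebyshev polynomials, so it preserves $\cP(\G,d,p)$. Taylor's formula and Bernstein's inequality give $\|F-S_iF\|_\K\le13d^2m^{-2}\|F\|_\K$ on this space. Hence $\|F-SF\|_\K\le\frac\eps2\|F\|_\K$. It follows that $S$ is invertible there and that $\|S^{-1}F-F\|_\K\le\eps\|F\|_\K$. So
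\[
H\coloneqq S^{-1}F-\bigl(\lambda^\star(F)-\eps\|F\|_\K\bigr)I_p
\]
is PSD on $\K$, and \eqref{eq:Lbound} is the inequality $L(SH)\ge0$.

Write $H=\sum_\ell h_\ell$, where $h_\ell$ is a continuous PSD function of $\x(\mI_\ell)$. This is trivial for $b=1$, and it is Lemma \ref{lem:dp} for $p=1$. Then $Sh_\ell$ is the integral of $h_\ell(z)\prod_{i\in\mI_\ell}\tilde k(x_i,z_i)$ over $z$ against the product Chebyshev measure, where $\tilde k(\cos\theta,\cos\phi)=\frac12(k_m(\theta-\phi)+k_m(\theta+\phi))$. For fixed $z_i$, the polynomial $\tilde k(x_i,z_i)$ has degree at most $m$ and is nonnegative on $[-1,1]$. By the Markov--Luk\'acs theorem \cite{Sze}, it equals $s_0+(1-x_i^2)s_1$ with SOS polynomials $s_0,s_1$ of degrees at most $m$ and $m-2$. For fixed $z$, the integrand is therefore a sum of terms $g_J\varphi\varphi^\T$ allowed in \eqref{eq:mom}. Thus $L(Sh_\ell)\ge0$.
\end{proof}

\subsection{Optimality Among All Relaxations}
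For the lower bounds, $\K\subseteq\R^n$ may be any compact set with nonempty interior. We first pass from labels to polynomials.

\begin{lem}\label{lem:interp}
There is $c_\K\in(0,1]$ with the following property. For $1\le N'\le c_\K d$, there are points $\x_a\in\K$, $a\in[N']^n$, such that every $\G$-pairwise map $\Phi\colon[N']^n\to\psd^p$ has an interpolant $F\in\cP(\G,d,p)$ with $F(\x_a)=\Phi(a)$ and $F(\K)\subseteq\operatorname{conv}\Phi([N']^n)$.
\end{lem}
\begin{proof}
After scaling, $\K\subseteq[-1,1]^n$, and $\K$ contains a product of intervals $J_i$ of positive length. Let $D=\lfloor d/4\rfloor$, and let $\xi$ run over the zeros of the Chebyshev polynomial $\mathsf T_D$. The Hermite--Fej\'er polynomials \cite{Sze}
\[
\varphi_\xi(x)=(1-\xi x)\Bigl(\frac{\mathsf T_D(x)}{D(x-\xi)}\Bigr)^2
\]
have degree at most $d/2$, are nonnegative on $[-1,1]$, and sum to $1$. Moreover, $\varphi_\xi$ equals $1$ at $\xi$ and $0$ at the other zeros.

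The zeros are equally spaced in angle. So if $c_\K$ is small enough, each $J_i$ contains $N'$ zeros $\xi_{i,1},\dots,\xi_{i,N'}$. Let $\varphi_{i,1},\dots,\varphi_{i,N'}$ be the corresponding polynomials, and add the polynomials of all unused zeros to $\varphi_{i,1}$. Take $\x_a=(\xi_{i,a_i})_i$ and
\[
F(\x)=\sum_{a}\Phi(a)\prod_{i=1}^n\varphi_{i,a_i}(x_i).
\]
Since $\sum_{a_i}\varphi_{i,a_i}=1$, a term of $\Phi$ that depends only on $a_i$ and $a_j$ becomes a polynomial in $x_i$ and $x_j$ of degree at most $d$.
\end{proof}

\begin{lem}\label{lem:reduce}
Let $\cH$, $f$, $\delta$ and $c$ be as in Corollary \ref{cor:hard}. Let $C\ge1$, $N\ge9$ and $1\le N'\le c_\K d$. Suppose that for each table $X$ there is a $\G$-pairwise map $\Phi_X\colon[N']^n\to\psd^p_+$, and for each $s\in[N]^k$ there are $a_s\in[N']^n$ and $\y_s\in\R^p$, such that
\[
\|\Phi_X(a)\|\le C\ \text{ for all }a,\qquad|\y_s|^2\le C,\qquad\bigl|\y_s^\T\Phi_X(a_s)\y_s-f(X[s])\bigr|\le\delta/2 .
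\]
Then $\sigma_\K\bigl(\G,d,p,\delta/(2C^2)\bigr)+1\ge c\,(N/\log N)^{\tw(\cH)+1}$.
\end{lem}
\begin{proof}
The interpolant $F_X$ of $\Phi_X$ is PSD on $\K$ and has $\|F_X\|_\K\le C$. A relaxation of size $\sigma$ with error at most $\delta/(2C^2)$ therefore has $\lambda(F_X)\ge-\delta/(2C)$. By Lemma \ref{lem:factor}, the matrix with entries $\y_s^\T\Phi_X(a_s)\y_s+\delta|\y_s|^2/(2C)$ has PSD rank at most $\sigma+1$. These entries are within $\delta$ of $f(X[s])$, so Corollary \ref{cor:hard} applies.
\end{proof}

\begin{thm}\label{thm:main}
Let $\G$ be a graph on $[n]$ with treewidth $w$, and let $\K\subseteq\R^n$ be compact with nonempty interior. There are $\eps_0,c>0$, depending only on $\G$ and $\K$, such that
\[
\sigma_\K(\G,d,p,\eps_0)\ge c\Bigl(\frac d{\log d}\Bigr)^{w+1}\qquad\text{for all }d\ge2\text{ and }p\ge1 .
\]
In particular, $\sigma_\K(\G,d,1,\eps)=d^{w+1-o(1)}$ for $\K=[-1,1]^n$ and every fixed $\eps\in(0,\eps_0]$.
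\end{thm}
\begin{proof}
Apply Lemma \ref{lem:reduce} with $\cH=\G$, $N=N'=\lfloor c_\K d\rfloor$, $\Phi_X(a)=f(X[a])I_p$, $a_s=s$ and $\y_s=e_1$. We may take $C=\max\{1,\max f\}$. This proves the bound for large $d$, and decreasing $c$ covers the remaining degrees. The last statement follows from Theorem \ref{thm:upper}.
\end{proof}

\begin{exmp}
On a cycle of length at least four, every monomial involves at most two variables, and the objective has $O(d^2)$ coefficients. The treewidth is $2$, so the optimal size is nevertheless $d^{3-o(1)}$. On the $k\times k$ grid with $k\ge2$, there are still $O(d^2)$ coefficients, and the optimal size is $d^{k+1-o(1)}$. In both cases, the cost of the edges added by the chordal extension cannot be avoided.
\end{exmp}

\section{Correlative Sparsity for Matrix Objectives}\label{sec:matrix}

For $p\ge2$, the relaxations \eqref{eq:mom} need not converge when $b\ge2$ \cite[Example 5.1]{MWG}. This section shows what it costs to restore convergence.

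\subsection{A Convergent Sparse Hierarchy}
We combine scalar relaxations along a net of directions.

\begin{thm}\label{thm:net}
Let $\K=[-1,1]^n$, $0<\eps\le1$ and $w=\tw(\G)$. There is a constant $C_n'$, depending only on $n$, such that
\[
\sigma_\K(\G,d,p,\eps)\le C_n'\,(96/\eps)^p\,\bigl(d/\sqrt\eps\bigr)^{w+1}.
\]
\end{thm}
\begin{proof}
Let $\eta=\eps/32$, and let $\mathcal N$ be an $\eta$-net of the unit sphere of $\R^p$ with at most $(3/\eta)^p$ points. For each $v\in\mathcal N$, introduce two functionals $L_v^+$ and $L_v^-$. Require each to satisfy the inequalities in \eqref{eq:mom} for $p=1$, at the order that Theorem \ref{thm:upper} prescribes for error $\eps/2$. Consider
\[
\inf\ \sum_{v\in\mathcal N}(L_v^+-L_v^-)(v^\T Fv)\quad\mathrm{s.t.}\quad\sum_{v\in\mathcal N}(L_v^+-L_v^-)(1)=1,\quad\mu\coloneqq\sum_{v\in\mathcal N}L_v^-(1)\le4\eta .
\]
This SDP has the stated size.

To see that it is a relaxation, note that $\y\y^\T-vv^\T$ has trace norm at most $2\eta$ when $\y,v$ are unit vectors with $|\y-v|\le\eta$. In any symmetric matrix, replacing the eigenvectors by nearby points of $\mathcal N$ leaves a remainder whose trace norm is at most $2\eta$ times the original one. Iterating, we obtain $\y\y^\T=\sum_vc_vvv^\T$, where the negative coefficients have total absolute value at most $2\eta/(1-2\eta)\le4\eta$. Taking traces gives $\sum_vc_v=1$. Define $Z_{\x,\y}$ by letting $L_v^\pm$ be $\max\{\pm c_v,0\}$ times evaluation at $\x$.

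Finally, let $\|F\|_\K=1$. Apply \eqref{eq:Lbound} to $L_v^+$ with $v^\T Fv$, and to $L_v^-$ with $-v^\T Fv$. Every feasible point then has objective value at least
\[
(\lambda^\star(F)-\eps/2)(1+\mu)-(1+\eps/2)\mu\ge\lambda^\star(F)-\eps/2-4\mu\ge\lambda^\star(F)-\eps .\qedhere
\]
\end{proof}

\subsection{The Cost of the Matrix Size}
The next theorem is proved for objectives $F=F_1(x_1)+\dots+F_n(x_n)$. These belong to $\cP(\G,d,p)$ for every $\G$. The point is that the eigenvector can carry labels from one variable to another.

\begin{thm}\label{thm:matrix}
There is an absolute constant $\kappa>0$ with the following property. For every compact $\K\subseteq\R^n$ with nonempty interior, there are $\eps_0,c>0$ such that for every graph $\G$ on $[n]$, including the graph with no edges:
\begin{enumerate}
\item[\upshape(i)] if $\rho\coloneqq\min\{p,d\}\ge2$, then $\sigma_\K(\G,d,p,\eps_0)\ge c\,(\rho/\log\rho)^n$;
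\item[\upshape(ii)] if $d\ge3$ and $p\ge20n\log d$, then $\sigma_\K(\G,d,p,\eps_0)\ge c\,d^{\kappa n}$.
\end{enumerate}
\end{thm}
\begin{proof}
By decreasing $c$, we may assume that $\rho$ is large in (i) and that $d$ is large in (ii). We specify symmetric matrices by their quadratic forms and pad them with zeros to order $p$.

(i) Take $f$ and $\delta$ from Corollary \ref{cor:hard} for the complete graph on $[n]$, whose treewidth is $n-1$. Write $f(u)=\sum_{i\le j}f_{ij}(u_i,u_j)$ with $|f_{ij}|\le\mu_0$. Let $N=N'=\lfloor\min\{c_\K d,(p-1)/n\}\rfloor$, and use vectors $\y=(y_0,y_1,\dots,y_n)$ with $y_0\in\R$ and $y_j\in\R^N$. For a table $X$ and a label $a_i\in[N]$, let $D_{ij}(a_i)$ be the diagonal matrix with entries $f_{ij}(X_i(a_i),X_j(a'))$, $a'\in[N]$. Define
\[
\y^\T\Phi_X(a)\y=\sum_{i\le j}y_j^\T D_{ij}(a_i)\,y_j+\mu\sum_{j=1}^n|y_j-y_0e_{a_j}|^2+\frac\delta2y_0^2,\qquad\mu=n\mu_0+\frac{2n^3\mu_0^2}\delta .
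\]
Each term depends on at most one label, and $\|\Phi_X(a)\|$ is bounded independently of $N$, $X$ and $a$.

Put $r_j=y_j-y_0e_{a_j}$. The first sum is at least
\[
f(X[a])\,y_0^2-n\mu_0\sum_j\bigl(2|y_0||r_j|+|r_j|^2\bigr).
\]
Also $2n\mu_0|y_0||r_j|\le\delta y_0^2/(2n)+2n^3\mu_0^2|r_j|^2/\delta$. Hence $\Phi_X(a)\succeq0$. At $a_s=s$ and $\y_s=(1,e_{s_1},\dots,e_{s_n})$, the form equals $f(X[s])+\delta/2$. Lemma \ref{lem:reduce} now gives (i).

(ii) Expanders of bounded degree have treewidth linear in their number of edges \cite{GM}. So for some absolute $\kappa>0$ and every $n$, there is a graph $\cH$ with at most $n$ edges, no isolated vertices, and $\tw(\cH)+1\ge3\kappa n$. Let $[k]$ be its vertex set, so that $k\le2n$. Take $f$ from Corollary \ref{cor:hard}, and write $f(u)=\sum_{e=\{i,j\}}f_e(u_i,u_j)$ as a sum over the edges.

Let $N=\lfloor\sqrt{c_\K d}\rfloor$, $N'=N^2$ and $m=\lceil16\log N\rceil$. Two independent random vectors in $\{\pm m^{-1/2}\}^m$ have inner product above $1/2$ with probability at most $\exp(-m/8)\le N^{-2}$. Hence there are unit vectors $v_1,\dots,v_N\in\R^m$ at mutual distance at least $1$. Use vectors $\y=(y_0,y_1,\dots,y_k)$ with $y_0\in\R$ and $y_i\in\R^m$. Their dimension is $km+1\le20n\log d\le p$.

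Assign a different variable to each edge $e=\{i,j\}$, and read its label as a pair $(a_{e,i},a_{e,j})\in[N]^2$. With $\mu=2\sum_e\max|f_e|$, define
\[
\y^\T\Phi_X(a)\y=\sum_{e=\{i,j\}}\Bigl(f_e\bigl(X_i(a_{e,i}),X_j(a_{e,j})\bigr)y_0^2+\mu|y_i-y_0v_{a_{e,i}}|^2+\mu|y_j-y_0v_{a_{e,j}}|^2\Bigr).
\]
Again each term depends on the label of one variable, and the norm is bounded independently of $N$, $X$ and $a$.

If two edges give different labels to a common vertex, the two corresponding squares add up to at least $\mu y_0^2/2$. The form is then nonnegative by the choice of $\mu$. Otherwise the labels come from a single $s\in[N]^k$, and the form is at least $f(X[s])y_0^2\ge0$. Let $a_s$ be these consistent labels, and let $\y_s=(1,v_{s_1},\dots,v_{s_k})$. There the form equals $f(X[s])$. Lemma \ref{lem:reduce} gives a lower bound of order $(\sqrt d/\log d)^{\tw(\cH)+1}$, which exceeds $d^{\kappa n}$ for large $d$.
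\end{proof}

\begin{rem}
Suppose that relaxations on the cube could reach every error $\eps$ with size $C(n,\eps)\,2^{o(p)}d^{\phi(w)}$, for some function $\phi$. Take the graph with no edges on $n>\phi(0)/\kappa$ vertices, and let $p=\lceil20n\log d\rceil$. The size would be $d^{\phi(0)+o(1)}$, contradicting (ii). So the factor exponential in $p$ in Theorem \ref{thm:net} is necessary. By (i) and Theorem \ref{thm:upper}, when $p\ge d$ the dense relaxation is optimal for every graph up to a factor $O(p(\log d)^n)$.
\end{rem}

\section{Conclusions}\label{sec:concl}

For every sparsity graph and every fixed matrix size, the optimal exponent of the degree in a semidefinite relaxation is the treewidth plus one. For scalar objectives on the cube, the usual chordal construction attains it. For matrix objectives, the loss of convergence found in \cite{MWG} reflects an obstruction shared by all semidefinite relaxations. A scalable method for large PMIs must use structure beyond correlative sparsity, such as matrix sparsity \cite{MWG} or commutation \cite{Guo}.

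The bounds are worst-case statements for a fixed graph as the degree grows, and we have not estimated the constants $\eps_0$ and $c$. They concern the total size of a relaxation whose feasible region is independent of the objective. They do not bound general algorithms: fast matrix multiplication, for example, detects cliques with a smaller exponent than enumeration \cite{NP}. We do not know whether the logarithmic factors can be removed, nor the exact exponent when $p$ lies between $\log d$ and $d$.

\end{document}
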